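\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Rigidity of exceptional domains]{Rigidity of exceptional domains with slowly growing roof function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an exceptional domain in $\R^3$ with finitely many boundary components and roof function of order $o((\log|x|)^{3/2})$ is the exterior of a ball or the exterior of an unbounded solid of revolution contained in a cylinder. In the second case the roof function is, up to a bounded error, a multiple of the logarithm of the distance to the axis. We assume no periodicity, no curvature bound, no stability and nothing about the shape of the domain at infinity. In dimensions $N\ge4$ we prove rotational symmetry when the complement lies in a cylinder. These are counterparts of theorems of Meeks and of Korevaar, Kusner and Solomon on surfaces of constant mean curvature.
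\end{abstract}
\maketitle

\section{Introduction and main result}

A smooth domain $\Omega\subsetneq\R^N$ is called \emph{exceptional} if the overdetermined problem
\begin{equation}\label{eq:main}
\Delta u=0,\quad u>0\quad\text{in }\Omega,\qquad\quad u=0,\quad|\nabla u|=1\quad\text{on }\partial\Omega
\end{equation}
has a solution $u\in C^2(\ov\Omega)$, the \emph{roof function}. Such functions are entire classical solutions of the one-phase Bernoulli problem. Hauswirth, H\'elein and Pacard \cite{HHP} asked for their classification. In the plane, after work of Khavinson, Lundberg and Teodorescu \cite{KLT}, Traizet \cite{Tr} determined all exceptional domains with finitely many boundary components.

Much less is known for $N\ge3$. If $K:=\R^N\setminus\Omega$ is compact, then it is a ball by results of Reichel \cite{Re} and Sirakov \cite{Si}; see also \cite{KLT}. Liu, Wang and Wei \cite{LWW} found an example of catenoid type. In $\R^3$, stable solutions are one-dimensional by a theorem of Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS}, and solutions of finite Morse index are axially symmetric by a theorem of Fern\'andez-Real, Florit-Simon and Serra \cite{FFS}. Liu, Wang, Wei and Yang \cite{LWWY} then showed that the exterior of a ball and the domain of \cite{LWW} are the only nonflat examples of finite index in $\R^3$. They also characterized the latter by the fact that $\Omega$ has two ends.

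These theorems do not reach the exterior of a cylinder, which has infinite index, or the periodic domains of revolution that bifurcate from it. Such domains were constructed by Fall, Minlend and Weth \cite{FMW} for $N=3$ and by Minlend, Weth and Wu \cite{MWW} for $N\ge4$. Their roof functions grow logarithmically for $N=3$ and are bounded for $N\ge4$. In electrostatic terms, $K$ is an unbounded conductor in equilibrium whose charge is uniformly distributed on its surface. It is natural to ask what remains of Reichel's theorem for such conductors. A priori they might be half-infinite wires, helices, bundles of wires, or wires that bend or thicken at infinity. We show that none of this happens in $\R^3$ if the potential grows slowly.

Our only topological hypothesis is
\begin{itemize}
\item[(C)] there is a constant $\ell_0$ such that any two points of $K$ are joined by a finite sequence of points of $K$ with consecutive distances at most $\ell_0$.
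\end{itemize}
It holds whenever $\partial\Omega$ has finitely many components, and it also allows infinite rows of bounded components. We write $x=(x',x_N)\in\R^{N-1}\times\R$.

\begin{Theorem}\label{Theo1}
Let $\Omega\subset\R^3$ be an exceptional domain satisfying {\rm(C)}, and assume that
\begin{equation}\label{eq:growth}
u(x)=o\bigl((\log|x|)^{3/2}\bigr)\qquad\text{as }|x|\to\infty.
\end{equation}
Then, after a rigid motion, one of the following holds for some $a>0$.
\begin{itemize}
\item[(i)] $\Omega=\{|x|>a\}$ and $u(x)=a-a^2/|x|$.
\item[(ii)] $K$ is contained in a cylinder $\{|x'|\le C\}$ and is unbounded in both directions. The function $u$, extended by zero to $K$, depends only on $|x'|$ and $x_3$ and is nondecreasing in $|x'|$. Moreover, $u(x)-a\log(2+|x'|)$ is bounded on $\R^3$.
\end{itemize}
\end{Theorem}

The domains of \cite{FMW} show that in case (ii) the set $K$ need not be a straight cylinder. The theorem also exhibits two gaps in the possible growth of roof functions, one below and one above the logarithm. We record the first.

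\begin{Corollary}\label{Cor1}
The exteriors of balls are the only exceptional domains in $\R^3$ that satisfy {\rm(C)} and have a roof function of order $o(\log|x|)$.
\end{Corollary}

Thus the contrast between $N=3$ and $N\ge4$ observed in \cite{MWW} belongs to the problem and not to the constructions. In particular, the conjecture of Berestycki, Caffarelli and Nirenberg \cite[p.~1110]{BCN} holds for harmonic functions in $\R^3$, whereas by \cite{MWW} it fails for them in every higher dimension. This special case concerns bounded $u$ and needs only Lemma~\ref{lem:mass} and Reichel's theorem. The difficulty of Theorem~\ref{Theo1} lies with unbounded $u$.

The last part of the proof works in every dimension. It shows that the rotational ansatz of \cite{MWW} involves no loss of generality.

\begin{Theorem}\label{Theo2}
Let $N\ge4$, and let $\Omega\subset\R^N$ be an exceptional domain satisfying {\rm(C)} whose complement is unbounded and contained in $\{|x'|\le C\}$. Then $u$ is bounded. After a translation, it depends only on $|x'|$ and $x_N$ and is nondecreasing in $|x'|$.
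\end{Theorem}

Our models come from the theory of properly embedded surfaces of nonzero constant mean curvature and finite topology. Meeks \cite{Me} proved that there are no such surfaces with one end and that those with two ends lie in a cylinder. Korevaar, Kusner and Solomon \cite{KKS} proved that the latter are rotational. Analogues for overdetermined problems have been proposed in \cite{RS,CFM}. Problem \eqref{eq:main} differs from these settings in that distant parts of $K$ interact through the Newton kernel.

Some growth restriction is necessary in Theorem~\ref{Theo1}, as is shown by products of planar exceptional domains with a line and by the examples in \cite{BK}. The exponent $3/2$ has the following heuristic meaning: $k$ thin strands of $K$ going to infinity in different directions should produce the growth $(\log|x|)^{k/2}$. We do not know whether a domain with three such strands exists. We also make no claim that the domains in (ii) are periodic.

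The paper is organized as follows. In Section~\ref{sec:pot} we write $u$ as the potential of the surface measure of $\partial\Omega$ and estimate this measure. In Section~\ref{sec:refl} we reflect in very large spheres to obtain an inequality for the electrostatic force at exposed points of $K$. This uses the method of Alexandrov and Serrin \cite{Se} in its moving spheres form (cf.\ \cite{LZ}), and it requires no control of $\partial\Omega$ at unit scale. In Section~\ref{sec:conf} we use Carleman's method \cite{Ca} to find large spheres that meet $K$ in only two small spots. An improvement of flatness by barriers, in the spirit of Savin \cite{Sa}, then confines $K$ to a sublinear neighborhood of a line. In Section~\ref{sec:sym} we prove symmetry. As in \cite{KKS} we tilt the planes, but because of the long-range interaction we move all tangent planes of a concave barrier at the same time. The proofs are completed in Section~\ref{sec:proof}. Two appendices contain standard estimates.

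\section{The roof function as a potential}\label{sec:pot}

We extend $u$ by zero to $K$. Then $u$ is Lipschitz by Lemma~\ref{lem:A}, and $\Delta u=\mu$, where $\mu$ is the surface measure of $\partial\Omega$. After a dilation and a translation, (C) holds with $\ell_0=1$ and $0$ is an interior point of $K$. The sequences in (C) will be called \emph{chains}. Positive constants $c,C$ may depend on $\Omega$, but not on points, radii or auxiliary parameters unless this is indicated. We write $X\asymp Y$ if $cY\le X\le CY$.

In this section we assume that
\begin{equation}\label{eq:standing}
N=3,\qquad K\text{ is unbounded},\qquad\text{(C) and \eqref{eq:growth} hold}.
\end{equation}
Let $m(x,s)$ be the mean of $u$ on $\partial B_s(x)$. Then $\partial_sm=\mu(B_s(x))/(4\pi s^2)$, so that
\begin{equation}\label{eq:mum}
\mu(B_s(x))\le8\pi s\,m(x,2s),\qquad\int_{B_r}\frac{d\mu(y)}{|y|}=4\pi m(0,r)+\frac{\mu(B_r)}r .
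\end{equation}
It follows that
\begin{equation}\label{eq:rep}
u(x)=\frac1{4\pi}\int\Bigl(\frac1{|y|}-\frac1{|x-y|}\Bigr)d\mu(y).
\end{equation}
Indeed, the integral converges and is at most $C\log^{3/2}(2+|x|)$. The difference of the two sides is therefore harmonic and bounded below by $-o(|x|)$. Hence it is constant, and it vanishes at $0$.

We shall work with the smoothed quantities
\begin{align*}
M(x,s)&:=\frac1{4\pi}\int\Bigl(\frac1{|y|}-\frac1{s+|x-y|}\Bigr)d\mu(y)=u(x)+\frac1{4\pi}\int\frac{s\,d\mu(y)}{|x-y|(s+|x-y|)},\\
\Theta(x,s)&:=s\,\partial_sM(x,s)=\frac s{4\pi}\int\frac{d\mu(y)}{(s+|x-y|)^2},\qquad\omega(x,s):=\frac{\Theta(x,s)}{M(x,s)},
\end{align*}
and we omit $x$ when $x=0$. Comparing kernels gives
\begin{equation}\label{eq:basic}
0<\Theta\le M,\quad u\le M,\quad s|\nabla_xM|\le\Theta,\quad M-2\Theta\le m\le M,\quad\mu(B_s(x))\le16\pi s\,\Theta .
\end{equation}
In particular, $M$, $\Theta$ and $\omega$ change only by bounded factors if $s$ is changed by a bounded factor and $x$ is moved by $O(s)$. By \eqref{eq:mum} we have $M(x,s)\le C\log^{3/2}(2+|x|+s)$, and $M$ would be bounded if $u$ were. The function
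\begin{equation}\label{eq:h}
h_{x,s}(z):=u(z)+\frac1{4\pi}\int_{B_s(x)}\frac{d\mu(y)}{|z-y|}
\end{equation}
is positive and harmonic in $B_s(x)$, and $h_{x,s}(x)\le2M(x,s)$.

\begin{Lemma}\label{lem:mass}
Let $\eta\in(0,1)$, and let $s$ be large depending on $\eta$. If $K$ meets $B_{(1-\eta)s}(x)$ and $\omega(x,s)\le\frac14$, then
\[
\mu(B_s(x))\ge c(\eta)\,\frac{s}{\log s}\,M(x,s)\min\{1,M(x,s)\}.
\]
\end{Lemma}

\begin{proof}
Write $M=M(x,s)$, and let $g$ be the harmonic function in $B_s(x)$ with boundary values $u$. Since $g(x)=m(x,s)\ge M/2$, we have $g\ge c_1(\eta)M$ in $B_{(1-\eta/2)s}(x)$. Let $y\in K\cap B_{(1-\eta)s}(x)$. A chain starting at $y$ provides points $y_j\in K$ with $j\le|y_j-y|\le j+1$ for $1\le j\le J:=\lfloor\eta s/4\rfloor$. With $\varrho=c_2(\eta)\min\{1,M\}$ and $c_2$ small, we have $u\le c_1M/2$ on the spheres $\partial B_\varrho(y_j)$. Let $\nu$ be the sum of the uniform probability measures on these spheres. Its Newton potential is at most $C(\varrho^{-1}+\log s)$. Since $g-u$ is the Green potential of $\mu$ in $B_s(x)$,
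\[
\tfrac12c_1MJ\le\int(g-u)\,d\nu\le C(\varrho^{-1}+\log s)\,\mu(B_s(x)).\qedhere
\]
\end{proof}

For $x\in K$ and large $s$, the lemma and \eqref{eq:basic} give
\begin{equation}\label{eq:omlow}
s\,\partial_s\log M(x,s)=\omega(x,s)\ge c\,\frac{\min\{1,M(x,s)\}}{\log s}.
\end{equation}
Hence $M(r)\to\infty$, and $u$ is unbounded. Next we show that a fixed part of the potential comes from intermediate distances.

\begin{Lemma}\label{lem:spread}
There is $\omega_0>0$ such that, if $x\in K$, $\ell$ is large, $M(x,\ell)\ge2$ and $\omega(x,\ell)\le\omega_0$, then
\[
\int_{\ell^{0.9}<|y-x|<\ell}\frac{d\mu(y)}{|y-x|}\ge cM(x,\ell).
\]
\end{Lemma}

\begin{proof}
Let $s=\ell^{0.95}$. Then $M(x,s)\le(1-c)M(x,\ell)$. This is clear if $M(x,s)\le1$, and otherwise it follows by integrating \eqref{eq:omlow}. Thus
\[
cM(x,\ell)\le\int\Bigl(\frac1{s+|x-y|}-\frac1{\ell+|x-y|}\Bigr)d\mu(y).
\]
The region $|y-x|\le\ell^{0.9}$ contributes at most $C\ell^{-0.05}M(x,\ell)$, and the region $|y-x|\ge\ell$ at most $C\Theta(x,\ell)$. In between, the integrand is at most $|y-x|^{-1}$.
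\end{proof}

Conversely, $\omega$ is small where $K$ is close to a line.

\begin{Lemma}\label{lem:thin}
There are $\eps_0,\Lambda_0>0$ with the following property. Suppose that $\omega(r)\le\eps_0$ and that $K\cap B_r$ lies within distance $A\le r/\Lambda_0$ of a line $L$. Then $\mu(B_r)\le CrM(r)/\log(r/A)$. If moreover $|x|\le r/2$, $\dist(x,L)\le A$ and $\Lambda_0A\le s\le r$, then
\[
\omega(x,s)\le\frac C{\log(s/A)}+C\omega(r)\Bigl(\frac sr\Bigr)^{1/2},\qquad M(x,s)\ge cM(r)\Bigl(\frac{\log(s/A)}{\log(r/A)}\Bigr)^{C}.
\]
\end{Lemma}

\begin{proof}
For $\sigma\ge2A$ we integrate $h_{x,4\sigma}$ over $L\cap B_{3\sigma}(x)$. By \eqref{eq:h} and Harnack's inequality,
\[
\mu(B_\sigma(x)\cap B_r)\log(\sigma/A)\le C\sigma M(x,\sigma).
\]
For $x=0$ and $\sigma=r$ this is the first claim. It also gives
\[
\Theta(x,s)\le\frac{Cs}{\log(s/A)}\Bigl(\int_s^r\frac{M(x,\sigma)}{\sigma^2}\,d\sigma+\frac{M(r)}r\Bigr)+C\,\frac sr\,\Theta(r).
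\]
As long as $\omega(x,\cdot)\le\frac12$ on $[s,r]$, we have $M(x,\sigma)\le(\sigma/s)^{1/2}M(x,s)$ on this interval, and the bound for $\omega(x,s)$ follows. For suitable $\eps_0,\Lambda_0$ this bound is at most $\frac14$. By continuity it therefore holds down to $s=\Lambda_0A$. Integrating it yields the bound for $M$.
\end{proof}

\section{Reflection in planes and in large spheres}\label{sec:refl}

Let $H$ be an open half-space in $\R^N$ or, if $N=3$, a ball $B_\rho(q)$. Let $x^*$ be the reflection or inversion of $x$ in $\partial H$. For a half-space we set $u^*(x)=u(x^*)$ and let $\delta$ be the signed distance to $\partial H$, positive in $H$. For a ball we always work away from $q$ and set
\[
u^*(x)=\frac{\rho}{|x-q|}\,u(x^*),\qquad\delta(x)=\frac{\rho^2-|x-q|^2}{2\rho}.
\]
In both cases the transform of $x\mapsto|x-y|^{2-N}$ is
\begin{equation}\label{eq:kernel}
x\mapsto\bigl(|x-y|^2+4\delta(x)\delta(y)\bigr)^{\frac{2-N}2}.
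\end{equation}
The function $W=W_H:=u-u^*$ vanishes on $\partial H$ and is superharmonic in $\Omega$. For $x\in K$, the inequality $W(x)\ge0$ means that $x^*\in K$. On the boundary of $\Omega^*:=\{u^*>0\}$ we have $|\nabla u^*|=1$ for a half-space and $|\nabla u^*|=(\rho/|x-q|)^3$ for a ball. In particular, $W\not\equiv0$ for every ball if $K$ is unbounded, since $\partial\Omega$ is then unbounded.

\begin{Lemma}\label{lem:open}
Let $U$ be open and $U'\subset U$ compact. If $W_H\not\equiv0$ and $W_H\ge0$ in $H\cap U$, then $W_{\tilde H}\ge0$ in $\tilde H\cap U'$ for all $\tilde H$ of the same type sufficiently close to $H$.
\end{Lemma}

\begin{proof}
We first note that $W>0$ in $\Omega\cap H\cap U$. Otherwise $W$ vanishes on an open set, hence on a component of $\Omega\cap\Omega^*$. This component is then also closed in the connected set $\Omega$ (with $q$ removed). So $u=u^*$ in $\Omega$, hence also in $\Omega^*$, and $W\equiv0$.

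Suppose that $H_j\to H$, $x_j\in H_j\cap U'$, $W_{H_j}(x_j)<0$ and $x_j\to x$. Then $W(x)=0$ and $x\in\ov{\Omega^*}$. If $x\in H$, then $\Omega^*\subset\Omega$ near $x$ and the two boundaries touch at $x$. Hopf's lemma gives $1-|\nabla u^*(x)|>0$, which is false.

Thus $x\in\partial H$. Let $n$ be the inner normal of $H$ at $x$. Put $v=u$ for a half-space and $v=|\cdot-q|^{1/2}u$ for a ball, so that $W$ is a positive multiple of $y\mapsto v(y)-v(y^*)$. The mean value theorem on the segments joining the $x_j$ to their mirror images shows that $\partial_nv(x)\le0$, the gradient being taken from $\ov\Omega$. By Hopf's lemma this excludes $x\in\Omega$. So $x\in\partial\Omega$, and $\nu:=\nabla u(x)$ satisfies $\nu\cdot n\le0$. Since $W\ge0$, in fact $\nu\cdot n=0$.

Near $x$, the function $W$ is now positive and harmonic in the corner $\Omega^*\cap H$, which the vector $n+\nu$ enters. Replace $u|_{\ov\Omega}$ by a $C^2$ extension near $x$. Then $W=0$ on $\partial H$, $\nabla W(x)=0$ and $\Delta W(x)=0$, so $W_{\nu\nu}(x)=W_{nn}(x)=0$. Since $n$ is tangent to $\partial\Omega$ and to $\partial\Omega^*$, the derivative $W_{n\nu}(x)=\partial_n|\nabla u|-\partial_n|\nabla u^*|$ equals $-3/\rho$ for a ball and $0$ for a half-space. The first case contradicts $W>0$. The second contradicts Serrin's corner lemma \cite[Lemma 1]{Se}, by which the first or the second derivative of $W$ in the direction $n+\nu$ is positive.
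\end{proof}

The main result of this section is the following. Roughly speaking, the charge behind an exposed point of $K$ cannot push it much harder than the charge in front of it pushes back.

\begin{Proposition}\label{prop:force}
Assume \eqref{eq:standing}. Let $\ell$ be large, $\ell\le\rho\le\ell^{1.1}$, $|e|=1$, and $x_0\in K$ with $|x_0|\le\ell^2$. Suppose that
\[
D(y):=\frac{|y-x_0|^2}{4\rho}-(y-x_0)\cdot e\ge0\qquad\text{for }y\in K\cap B_\ell(x_0).
\]
Then
\begin{equation}\label{eq:force}
\int_{\ell^{0.9}<|y-x_0|<\ell}\frac{D(y)\,d\mu(y)}{|y-x_0|^3}\le C\Bigl(\frac{M(x_0,\ell)}\rho+\int_{|y-x_0|\ge\ell}\frac{((y-x_0)\cdot e)_+}{|y-x_0|^3}\,d\mu(y)\Bigr).
\end{equation}
\end{Proposition}

\begin{proof}
We use coordinates centered at $x_0$ and write $M=M(x_0,\ell)$ and $h=h_{x_0,\ell}$. Let $G$ be the left side of \eqref{eq:force} and $E$ the bracket on the right. We suppose that $G\ge C_1E$ with $C_1$ large, and we show that $K$ contains a large ball.

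Put $d=\ell^{1/2}$ and $a=\sqrt{\rho d}\le\ell^{0.8}$. For a unit vector $\tilde e$ with $|\tilde e-e|\le d/a$ and for $\tau\in[-2d,d]$, let $H$ be the ball with center $\rho\tilde e$ and radius $\tilde\rho=(\rho^2+2\rho\tau)^{1/2}$. Then
\[
\frac{\tilde\rho}\rho\,\delta(y)=\tau+y\cdot\tilde e-\frac{|y|^2}{2\rho}\le\tau+d\Bigl(\frac{|y|}a-\frac{|y|^2}{4a^2}\Bigr)-D(y).
\]
Hence the cap $\mathcal C:=K\cap H\cap B_\ell$ lies in $B_{5a}$ and is empty for $\tau=-2d$. Moreover, $\delta\le-D/2$ on $K\cap B_\ell\setminus B_{5a}$. We claim that, for a large constant $\Lambda$,
\begin{equation}\label{eq:claim}
W\ge0\ \text{ on }\mathcal C\qquad\Longrightarrow\qquad W\ge0\ \text{ in }H\cap B_{\Lambda a}.
\end{equation}

By \eqref{eq:h} and \eqref{eq:kernel} we have $W=V+Z_1+Z_2$. Here $Z_2=h-h^*$, while $V$ and $Z_1$ are the integrals of
\[
\frac1{4\pi}\Bigl[\bigl(|x-y|^2+4\delta(x)\delta(y)\bigr)^{-1/2}-|x-y|^{-1}\Bigr]d\mu(y)
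\]
over $|y|\le\ell^{0.9}$ and over $\ell^{0.9}<|y|<\ell$, respectively. Let $x\in H\cap B_{\Lambda a}$. The constants below do not depend on $\Lambda$ if $\ell$ is large. In $Z_1$ we have $\delta(y)\le0$ and $|\delta(x)\delta(y)|\le C\Lambda a|y|=o(|y|^2)$. Therefore
\[
Z_1(x)\asymp\delta(x)\tilde G,\qquad\tilde G:=\int_{\ell^{0.9}<|y|<\ell}\frac{|\delta(y)|}{|y|^3}\,d\mu(y)\ge\frac G2 .
\]
As for $Z_2$, we have $|x-x^*|\asymp\delta(x)$, the direction of $x-x^*$ is $e+O(\Lambda a/\rho)$, and the Kelvin factor is $1+O(\delta(x)/\rho)$. Also $|\nabla^kh|\le CM\ell^{-k}$ in $B_{\ell/2}$ for $k\le2$, and $a\rho\le\ell^{1.9}$. It follows that
\[
Z_2(x)=|x-x^*|\,\partial_eh(0)+O\Bigl(\delta(x)\frac M\rho\Bigr),\qquad\partial_eh(0)=-\frac1{4\pi}\int_{|y|\ge\ell}\frac{y\cdot e}{|y|^3}\,d\mu(y)\ge-E.
\]
For large $C_1$ we obtain $Z_1+Z_2\asymp G'\delta$ in $H\cap B_{\Lambda a}$, where $G'=\tilde G+(\partial_eh(0))_+$.

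The function $V$ is continuous on $\ov H$, vanishes on $\partial H$ and is superharmonic in $H\setminus\mathcal C$. If $W\ge0$ on $\mathcal C$, then $V\ge-CG'\delta$ on $\mathcal C$. Let $p$ be the point of $\partial H$ nearest to $0$, so that $|p|\le Cd\le a$. The Poisson kernel $\delta(x)|x-p|^{-3}$ is positive and harmonic in $H$, so the maximum principle gives
\[
V(x)\ge-CG'a^3\delta(x)|x-p|^{-3}\qquad\text{in }H.
\]
Thus $W\ge(c-C\Lambda^{-3})G'\delta\ge0$ on $H\cap\partial B_{\Lambda a}$. Now \eqref{eq:claim} follows from the maximum principle in $\Omega\cap H\cap B_{\Lambda a}$.

Fix $\tilde e$. The set of $\tau\in[-2d,d]$ for which $W\ge0$ on $\mathcal C$ is closed and contains $-2d$. It is open by \eqref{eq:claim} and Lemma~\ref{lem:open}, so it is the whole interval. For $\tau>0$ we have $0\in\mathcal C$, and therefore $0^*=-2\tau\tilde e\in K$. As $\tau$ and $\tilde e$ vary, these points fill a cone that contains a ball of radius $cd^2/a\ge c\ell^{0.2}$. This contradicts Lemma~\ref{lem:A}(ii) and \eqref{eq:growth}.
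\end{proof}

Taking $\rho=\ell^{1.1}$ and using Lemma~\ref{lem:spread}, we obtain an approximate convex hull property.

\begin{Corollary}\label{cor:convex}
Assume \eqref{eq:standing}. Let $\ell$ be large and $x_0\in K$, with $|x_0|\le\ell^2$, $M(x_0,\ell)\ge2$ and $\omega(x_0,\ell)\le\omega_0$. Let $\kappa>0$ and $\frac12\le|\xi|\le2$, and suppose that $(y-x_0)\cdot\xi\le-\kappa|y-x_0|^2$ on $K\cap B_\ell(x_0)$. Then
\[
\kappa\le C\ell^{-1.1}+\frac C{M(x_0,\ell)}\int_{|y-x_0|\ge\ell}\frac{((y-x_0)\cdot\xi)_+}{|y-x_0|^3}\,d\mu(y)\le C\ell^{-1.1}+C\,\frac{\omega(x_0,\ell)}\ell .
\]
\end{Corollary}

\section{Confinement of the complement}\label{sec:conf}

In this section we assume \eqref{eq:standing} and prove the following.

\begin{Theorem}\label{thm:conf}
After a rotation, $K\subset\{|x'|\le C(1+|x_3|)^{0.95}\}$. Moreover, $\omega(r)\le C/\log r$ for $r\ge2$.
\end{Theorem}

Let $\eps_1\in(0,\eps_0)$ be a small constant, to be fixed in Proposition~\ref{prop:improve}. We say that $K$ is \emph{$(\alpha,r)$-flat} if there is a line $L$ such that
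\begin{equation}\label{eq:flat}
\sup_{K\cap B_r}\dist(\cdot,L)\le\alpha r,\qquad\omega(r)\le\eps_1,\qquad\int_{|y|\ge r}\frac{\dist(y,L)}{|y|^3}\,d\mu(y)\le\eps_1\alpha\,\frac{M(r)}r .
\end{equation}

\begin{Proposition}\label{prop:start}
There are arbitrarily large $R$ such that $K$ is $((\log R)^{-0.6},R)$-flat.
\end{Proposition}

\begin{Proposition}\label{prop:improve}
There are $\zeta\in(0,1)$, $\eps_1$ and $r_*$ with the following property. If $r\ge r_*$, $r^{-0.05}\le\alpha\le(\log r)^{-0.6}$ and $K$ is $(\alpha,r)$-flat, then $K$ is $(\alpha/2,\zeta r)$-flat.
\end{Proposition}

We first explain how these propositions imply the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
Let $R$ be as in Proposition~\ref{prop:start} and $r_k=\zeta^kR$. By induction, $K$ is $(\alpha_k,r_k)$-flat with $\alpha_k=\max\{2^{-k}(\log R)^{-0.6},r_k^{-0.05}\}$, as long as $r_k$ exceeds a fixed constant. Since $R$ is arbitrarily large, for every large $r$ there is $\tilde r\in[r,r/\zeta]$ such that $K$ is $(\tilde r^{-0.05},\tilde r)$-flat. Lemma~\ref{lem:thin} gives $\omega(r^{0.97})\le C/\log r$, which is the second claim.

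Since $0\in K$, the set $K\cap B_r$ lies within distance $Cr^{0.95}$ of a line $L_r$ through $0$. Since $K$ meets $B_r\setminus B_{r/2}$, the angle between $L_r$ and $L_{2r}$ is at most $Cr^{-0.05}$. The lines $L_{2^k}$ thus converge at this rate, and the first claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
\emph{Step 1: many spheres meet $K$ in two spots.} Call $R$ \emph{good} if $K\cap\{||y|-R|\le1\}$ is contained in two open balls of radius $R(\log R)^{-2}$. If $R=e^t$ is not good, this set contains three points with mutual distances at least $Rt^{-2}$. Let $I$ be the function of Lemma~\ref{lem:B} with $x=0$. It is positive for large $t$ because $u$ is unbounded. For large $t$ it satisfies $I''+I'\ge qI$, where $q(t)=0$ if $e^t$ is good and $q(t)=\frac3{2t}-C\frac{\log t}{t^2}$ otherwise. Hence
\[
\bigl(\log(I+I')\bigr)'\ge\frac q{1+I'/I}\ge q-\frac3{2t}(\log I)'.
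\]
The last term is integrable because $\log I\le C\log t$. Therefore
\[
2I(T+1)\ge\int_T^{T+1}(I+I')\,dt\ge c\exp\int^Tq\,dt.
\]
By \eqref{eq:growth} we have $I(T)=o(T^{3/2})$, and so $\int_{\{e^t\text{ good}\}}dt/t=\infty$.

On the other hand, $\int^\infty t^{-0.1}\omega(e^t)\,dt<\infty$, because $\omega(e^t)$ is the derivative of $\log M(e^t)\le C\log t$. Consequently, for any constant $C_1\ge1$ there are arbitrarily large $r=2^k$ such that, with $t=\log r$,
\begin{equation}\label{eq:many}
|\{R\in[r,2r]:R\text{ good}\}|>C_1\bigl(t^{0.9}\omega(r)+t^{-1}\bigr)r.
\end{equation}
We fix such an $r$ and write $M=M(r)$. Note that \eqref{eq:many} implies $\omega(r)\le t^{-0.9}$.

\emph{Step 2: choice of $R$.} Cover $B_{4r}$ by $O(t^6)$ cubes $Q$ of side $rt^{-2}$, and let
\[
E_Q=\bigl\{\varrho:\ ||y|-\varrho|\le1\text{ for some }y\in K\text{ with }\dist(y,Q)\le2rt^{-2}\bigr\}.
\]
Call a component of $E_Q$ \emph{long} if its length is at least $rt^{-3}/2$. There are $O(t^7)$ long components in total. We choose a good $R\in[r,2r]$ such that, with $S(w)=\{||y|-R|\le w\}$,
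\begin{itemize}
\item[(a)] $\mu(S(w))\le t^{-0.9}Mw$ for all $w\in(0,r]$;
\item[(b)] $R$ has distance more than $rt^{-9}$ from all endpoints of long components.
\end{itemize}
This is possible by \eqref{eq:many}. Indeed, (a) fails on a set of measure at most $Ct^{0.9}\omega(r)r$ by the weak type maximal inequality, and (b) fails on a set of measure at most $Crt^{-2}$.

Let $rt^{-10}\le w\le R$ and $y\in K\cap S(w)$. By (a) and the bound on $\omega(r)$, we have $\Theta(y,s)\le Ct^{-0.9}M$ for $w/2\le s\le R$. Integrating in $s$, we get
\begin{equation}\label{eq:local}
M(y,s)\ge cM,\qquad\omega(y,s)\le Ct^{-0.9}\qquad\text{for }w/2\le s\le R.
\end{equation}
Lemma~\ref{lem:mass} now gives $\mu(B_{w/2}(y))\ge cwM/t$. Since $\mu(S(2w))\le Ct^{-0.9}Mw$, it follows that
\begin{equation}\label{eq:count}
\text{every $w$-separated subset of $K\cap S(w)$ has at most $Ct^{0.1}$ points.}
\end{equation}

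\emph{Step 3: the spots persist in a thin shell.} Let $y\in K\cap S(rt^{-9})\cap Q$. Follow a chain from $y$ until it first reaches distance $rt^{-2}$ from $y$. This chain contains $ct$ points that are $rt^{-3}$-separated, so by \eqref{eq:count} it leaves $S(rt^{-3})$. Hence $|y|$ lies in a long component of $E_Q$, and by (b) so does $R$. This means that $y$ is within $Crt^{-2}$ of $K\cap S(1)$. Since $R$ is good, $K\cap S(rt^{-9})$ lies within $Crt^{-2}$ of two points, and thus of a line $L$.

\emph{Step 4: a convex barrier.} For each of the $O(\log t)$ numbers $w_j=2^{-j}R\ge rt^{-10}$, $j\ge0$, let $Z_j$ be a maximal $w_j$-separated subset of $K\cap S(w_j)$. The function
\[
\psi(y)=t^{-0.8}\sum_j\sum_{z\in Z_j}\bigl(|y-z|^2+w_j^2\bigr)^{1/2}
\]
is convex, and $|\nabla\psi|\le Ct^{-0.7}\log t$ by \eqref{eq:count}. For a unit vector $e\perp L$, let $x_0$ maximize $y\cdot e+\psi(y)$ on $K\cap\ov B_R$.

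Suppose that $\ell:=R-|x_0|>rt^{-9}$, and choose $j$ with $w_j/2<\ell\le w_j$. Then $x_0$ is within $w_j$ of $Z_j$, so $\nabla^2\psi\ge ct^{-0.8}/\ell$ in $B_\ell(x_0)$. We apply Corollary~\ref{cor:convex} with $\xi=e+\nabla\psi(x_0)$ and use \eqref{eq:local}. This gives $t^{-0.8}\le C\ell^{-0.1}+Ct^{-0.9}$, which is false for large $r$.

So $x_0\in S(rt^{-9})$ for every $e$. By Step 3 and the bound on $\nabla\psi$, the set $K\cap B_R$ lies within $CRt^{-0.7}\log t$ of $L$. Finally, $\omega(R)\le Ct^{-0.9}$, and the integral in \eqref{eq:flat} is at most $C\Theta(R)/R\le Ct^{-0.9}M(R)/R$. The proposition follows, whatever the value of $\eps_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Write $A=\alpha r$, $M=M(r)$, $t=\log r$ and $\ell_1=\alpha^{0.95}r$. We use a small parameter $\eta$. The constants are chosen in the order $\zeta,\eta,\eps_1,r_*$, and $o(1)$ refers to $r\to\infty$. Recall that $M\to\infty$ and $\alpha\to0$ in this limit.

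We may assume that $L$ is parallel to the $x_3$-axis. Since $0\in K$, we have
\begin{equation}\label{eq:tail}
|y'|\le2A\ \text{ on }K\cap B_r,\qquad\int_{|y|\ge r}\frac{|y'|+A}{|y|^3}\,d\mu(y)\le C\eps_1\alpha\,\frac Mr .
\end{equation}
For $x\in K\cap\ov B_{r/2}$ and a large constant $\Lambda$, Lemma~\ref{lem:thin} gives
\begin{align}
M(x,s)&\ge cM,&\omega(x,s)&\le C\eps_1+o(1)\quad\text{for }\ell_1/4\le s\le r,\label{eq:l1}\\
M(x,\Lambda A)&\ge\alpha^{0.01}M,&\omega(x,\Lambda A)&\le C/\log\Lambda+o(1).\label{eq:lA}
\end{align}
Fix a unit vector $e\perp e_3$.

\emph{Step 1: two necks.} We claim that there are numbers $s_\pm$ and $p_\pm$, with $|s_\pm\mp r/8|\le r/32$ and $|p_\pm|\le2A$, such that
\begin{equation}\label{eq:neck}
|y\cdot e-p_\pm|\le\eta A\qquad\text{for all }y\in K\cap B_r\text{ with }|y_3-s_\pm|\le\ell_1 .
\end{equation}
Let $q=\pm\frac r8e_3$. If $K$ misses $B_{r/64}(q)$, then \eqref{eq:neck} is vacuous for $s_\pm=\pm r/8$. Otherwise let $x_0$ maximize $y\cdot e-|y-q|^2/(8\rho)$ on $K\cap\ov B_{r/2}$. Here $\rho=c_1r/\alpha$, and the constant $c_1$ is so small that $|x_0-q|\le r/32$. The gradient of this function at $x_0$ is $\xi=e+O(\alpha)$. Proposition~\ref{prop:force} applies with $\ell=r/4$ and the direction $\xi/|\xi|$. By \eqref{eq:tail}, the right side of \eqref{eq:force} is at most $C\alpha M/r$.

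Take $s_\pm=x_0\cdot e_3$ and $p_\pm=x_0\cdot e$, and suppose that some $y$ violates \eqref{eq:neck}. In $B_{3\ell_1}(x_0)$ we have $D(w)=-(w-x_0)\cdot e+o(A)$. Since $D(y)\ge0$, it follows that $(y-x_0)\cdot e<-\eta A$. Let $B$ be the ball of radius $\Lambda A$ centered at $y-(\Lambda-\eta/4)Ae$. It lies in $B_{3\ell_1}(x_0)$, its distance from $x_0$ is at least $\eta A/2>r^{0.9}$, and $D\ge\eta A/2$ in $B$. By \eqref{eq:lA} and Lemma~\ref{lem:mass}, $\mu(B)\ge c(\eta)\alpha^{0.02}AM/t$. So \eqref{eq:force} gives
\[
c(\eta)\,\frac{\alpha^{0.02}A^2M}{t\,\ell_1^3}\le C\alpha\,\frac Mr,\qquad\text{that is,}\qquad\alpha^{-1.83}\le C(\eta)\,t.
\]
This contradicts $\alpha\le t^{-0.6}$ for large $r$.

\emph{Step 2: between the necks.} Let $P$ be the affine function with $P(s_\pm)=p_\pm$, so that $|P'|\le C\alpha$. Put $g(s)=\alpha|(s-s_-)(s-s_+)|^{1/2}$. Let $b=\eta g$ on $[s_-,s_+]$ and $b=C_1g$ elsewhere, with a large constant $C_1$. With $\kappa_0=Ar^{-1/2}\ell_1^{-3/2}$ and either choice of sign, we claim that
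\begin{equation}\label{eq:f}
f(y):=\pm\bigl(y\cdot e-P(y_3)\bigr)-b(y_3)+\kappa_0|y'|^2\le2\eta A\qquad\text{on }K\cap\ov B_{r/2}.
\end{equation}

Suppose not, and let $x$ be a maximum point. Since $\kappa_0A^2=o(A)$, it follows from \eqref{eq:neck} that $\ell:=\frac14\dist(x_3,\{s_-,s_+\})\ge\ell_1/4$. For large $C_1$ we also have $|x_3|\le r/4$, so $B_\ell(x)\subset B_{r/2}$. Let $\kappa=Ar^{-1/2}\ell^{-3/2}$. Then $\kappa\le8\kappa_0$ and $\alpha\le\kappa\ell=o(1)$. In $B_\ell(x)$ we have $-g''\asymp\kappa$ and $|g'|\le C\kappa\ell$, and hence $\nabla^2f\ge c\eta\kappa$. The vector $\xi=\nabla f(x)=\pm e+o(1)$ therefore satisfies $|\xi_3|\le C\kappa\ell$ and
\[
(y-x)\cdot\xi\le-c\eta\kappa|y-x|^2\qquad\text{on }K\cap B_\ell(x).
\]
For $y\in K\cap\ov B_{r/2}$ with $|y-x|\ge\ell$, the inequality $f(y)\le f(x)$ gives
\[
(y-x)\cdot\xi\le b(y_3)+|b'(x_3)||y-x|\le CA\Bigl(\frac{|y-x|}r\Bigr)^{1/2}+C\kappa\ell|y-x|\le C\kappa\ell|y-x|.
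\]
For $y\in K\setminus\ov B_{r/2}$ we have $(y-x)\cdot\xi\le C(|y'|+A+\kappa\ell|y-x|)$, and if $|y|<r$ the last term dominates. By Corollary~\ref{cor:convex}, \eqref{eq:tail} and \eqref{eq:l1},
\[
c\eta\kappa\le C\ell^{-1.1}+C\kappa\,\omega(x,\ell)+C\eps_1\frac\alpha r\le\bigl(C\eps_1+o(1)\bigr)\kappa.
\]
Here we used $\kappa\ell\ge\alpha\ge r^{-0.05}$ and $\ell\ge r^{0.95}$. This is a contradiction if $\eps_1$ is small in terms of $\eta$, and \eqref{eq:f} is proved.

\emph{Step 3: conclusion.} We apply \eqref{eq:f} with $e=e_1$ and $e=e_2$. This gives a line $\tilde L$ such that $\dist(\cdot,\tilde L)\le C\eta A$ on $K\cap B_{r/16}$, and $\dist(y,\tilde L)\le\dist(y,L)+C\alpha(r+|y|)$ for all $y$. By Lemma~\ref{lem:thin}, we have $\omega(\zeta r)\le C\eps_1\zeta^{1/2}+o(1)$, $M(\zeta r)\ge cM$ and
\[
\int_{|y|\ge\zeta r}\frac{\dist(y,\tilde L)}{|y|^3}\,d\mu(y)\le C\eps_1\alpha\,\frac Mr+C\alpha\,\frac{\mu(B_r)}{\zeta^3r^2}\le\bigl(C\eps_1+o(1)\bigr)\alpha\,\frac Mr .
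\]
The constants $c,C$ do not depend on $\zeta,\eta,\eps_1$. If we take $\zeta<\frac1{16}$ small and then $\eta$ small, we obtain \eqref{eq:flat} with $\alpha/2$, $\zeta r$ and $\tilde L$.
\end{proof}

\section{Moving planes along a concave barrier}\label{sec:sym}

In this section $N\ge3$ is arbitrary. We use the following two assumptions.
\begin{itemize}
\item[(A1)] $K$ is unbounded and contained in $\{|x'|\le C(1+|x_N|)^{0.95}\}$. Moreover, $u=o(|x|)$ and $u(x)=c_N\int(|y|^{2-N}-|x-y|^{2-N})\,d\mu(y)$ with $c_N>0$.
\item[(A2)] There is a positive function $\lambda$ on $[2,\infty)$ with $\lambda(r)/\lambda(s)\le C\max\{r/s,s/r\}^{0.1}$ and $\mu(B_r)\le C\lambda(r)r$. For every $\vt>0$ and all sufficiently large $r$,
\[
\mu(B_\sigma(\pm re_N))\asymp\lambda(r)\sigma\qquad\text{for }\vt r\le\sigma\le r,
\]
with constants independent of $\vt$.
\end{itemize}

\begin{Theorem}\label{thm:sym}
Assume {\rm(A1)} and {\rm(A2)}. After a translation, $u$ depends only on $|x'|$ and $x_N$ and is nondecreasing in $|x'|$.
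\end{Theorem}

We shall use the Phragm\'en--Lindel\"of principle in the following form. A superharmonic function in an open subset of a half-space is nonnegative if it has nonnegative lower limits on the boundary and is bounded below by $-o(|x|)$. In particular, if $H$ is a half-space and $W_H\ge0$ on $K\cap H$, then $W_H\ge0$ in $H$. The first lemma will be needed to verify (A2).

\begin{Lemma}\label{lem:two}
Under {\rm(A1)}, the coordinate $x_N$ is unbounded above and below on $K$.
\end{Lemma}

\begin{proof}
Suppose that $x_N$ is bounded below on $K$. Let $e$ be a unit vector close to $-e_N$, and let $H_\tau=\{x\cdot e>\tau\}$. The sets $K\cap H_\tau$ are bounded, and they are empty for large $\tau$. Since $K$ is unbounded, $W_{H_\tau}\not\equiv0$. By Lemma~\ref{lem:open} and continuity, $W_{H_\tau}\ge0$ in $H_\tau$ for all $\tau\in\R$. Reflecting the origin, we get $-se\in K$ for all $s>0$. So $K$ contains an open cone, contrary to (A1).
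\end{proof}

From now on we assume (A1) and (A2). We fix a small $\theta>0$, put $\vt=\theta^3$, and let $r_0$ be large depending on $\theta$. The symbol $o(1)$ refers to $r_0\to\infty$, and the constants $c,C$ do not depend on $\theta$ or $r_0$.

We consider affine functions $P:\R\to\R$ with $|P'|\le1/r_0$. Let $\delta_P$ and $W_P$ be associated with the half-space $H_P=\{x_1>P(x_N)\}$. By \eqref{eq:kernel}, we have $W_P=2(N-2)c_N\,\delta_PQ_P$ in $\Omega$, where
\begin{equation}\label{eq:Q}
Q_P(x)=-\int\delta_P(y)\int_0^1\bigl(|x-y|^2+4\tau\delta_P(x)\delta_P(y)\bigr)^{-N/2}d\tau\,d\mu(y).
\end{equation}
The quantity $Q_P(x)$ is continuous in $P$ and $x\in\Omega$, also across $\partial H_P$.

\begin{Lemma}\label{lem:Q}
Let $r:=|x|\ge r_0$.
\begin{itemize}
\item[(i)] If $x\in\ov H_P$ and $P(x_N)\ge\vt^4r$, then $x\in\Omega$ and $Q_P(x)>0$.
\item[(ii)] Let $\vt|x_N|\le|x'|\le\theta|x_N|$. Then $J(x):=\int|x-y|^{-N}d\mu(y)\asymp\lambda(r)|x'|^{1-N}$ and $|Q_0(x)|\le Cr^{0.95}J(x)$. If $|P(x_N)|,|\tilde P(x_N)|\le\vt^3r$ and $F=P-\tilde P$, then
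\[
\frac{Q_P(x)-Q_{\tilde P}(x)}{J(x)}\ge F(x_N)-\tfrac12|F(x_N)|-C|x'||F'|.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
(i) For $y\in K$ we have $y_1-P(y_N)\le-\vt^4r+o(1)(r+|y|)$. Thus $\delta_P\le-\vt^4r/4$ on $K\cap B_{2r}$, and $\delta_P(y)\le o(1)|y|$ on the rest of $K$. The inner integral in \eqref{eq:Q} is at least $|x-y|^{-N}$ if $\delta_P(y)\le0$, and at most $|x-y|^{-N}$ otherwise. By (A2), $Q_P(x)\ge(c\vt^4-o(1))\lambda(r)r^{2-N}>0$.

(ii) For $y\in K$ we have $|x-y|\ge c(|x'|+|x_N-y_N|)$. A dyadic decomposition and (A2) give the estimate for $J$, and also
\begin{equation}\label{eq:moment}
\int|x-y|^{1-N}d\mu(y)\le C|x'|J(x).
\end{equation}
Let $\delta$ belong to any convex combination of $P$ and $\tilde P$. Then $|\delta(x)|\le2|x'|$, and $|\delta(y)|\le C\vt|x-y|$ for $y\in K$. In particular, the inner integral in \eqref{eq:Q} is $(1+O(\vt))|x-y|^{-N}$. With (A1) and \eqref{eq:moment}, this gives the bound for $Q_0$.

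The partial derivatives of the integrand in \eqref{eq:Q} with respect to $\delta(y)$ and $\delta(x)$ are $-(1+O(\vt))|x-y|^{-N}$ and $O(\vt)|x-y|^{-N}$, respectively. Along the segment from $\tilde P$ to $P$, the derivatives of $\delta(x)$ and $\delta(y)$ are both of the form $-(1+o(1))F(x_N)+O(|x-y||F'|)$. The last claim now follows from \eqref{eq:moment}.
\end{proof}

The next proposition allows us to disregard infinity when moving planes. We identify $A\in\R$ with the constant affine function.

\begin{Proposition}\label{prop:core}
Let $A_0\ge-\vt^5r_0$ and $\sigma_0\in(0,1/r_0]$. Suppose that
\begin{equation}\label{eq:core}
W_P\ge0\ \text{ in }H_P\cap B_{1000r_0}\qquad\text{whenever }P(0)\ge A_0\text{ and }|P'|\le\sigma_0.
\end{equation}
Then $W_A\ge0$ in $H_A$ for all $A\ge A_0$.
\end{Proposition}

\begin{proof}
Let $\beta=0.99$ and $0<\eps\le\sigma_0$. For $A\ge A_0$ and $|s|\ge r_0/2$, let $P_{A,s}$ be the tangent at $s$ of the function $\sigma\mapsto A+\eps|\sigma|^\beta$. It lies above this function on the half-line containing $s$, and \eqref{eq:core} applies to it. Put
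\[
T_\pm=\{\pm x_N>100r_0,\ |x'|<\theta|x_N|\},\qquad\Gamma_\pm=\{\pm x_N\ge100r_0,\ |x'|=\theta|x_N|\}.
\]
Then $K\subset B_{200r_0}\cup T_+\cup T_-$ and $\Gamma_\pm\subset\Omega$. We shall prove that the closed set
\[
\mathcal Z=\bigl\{(A,s,x):\ A\ge A_0,\ |s|\ge r_0/2,\ x\in\Gamma_{\sgn s}\cap\ov H_{P_{A,s}},\ Q_{P_{A,s}}(x)\le0\bigr\}
\]
is empty.

\emph{Step 1.} Let $A\ge A_0$, and suppose that no triple in $\mathcal Z$ has first entry larger than $A$. We claim that
\begin{equation}\label{eq:tube}
W_{P_{A,s}}\ge0\quad\text{in }H_{P_{A,s}}\cap\bigl(T_{\sgn s}\cup B_{1000r_0}\bigr)\qquad\text{for all }|s|\ge r_0/2.
\end{equation}
Fix $s>0$, say, and consider $P=P_{A',s}$ with $A'>A$. Then $W_P\ge0$ on $H_P\cap\partial T_+$. Since $\beta>0.95$, the sets $K\cap H_P\cap T_+$ lie in a fixed compact subset of $T_+\cup B_{1000r_0}$, and they are empty for large $A'$. If $W_P\ge0$ on $K\cap H_P\cap T_+$, then $W_P\ge0$ in $H_P\cap T_+$ by the Phragm\'en--Lindel\"of principle. Finally, $W_P\not\equiv0$ by (A1), because $P'\ne0$. By Lemma~\ref{lem:open} and continuity, the inequality holds for all $A'>A$, and \eqref{eq:tube} follows.

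\emph{Step 2: $\mathcal Z$ is compact.} Let $(A,s,x)\in\mathcal Z$ and $P=P_{A,s}$. By Lemma~\ref{lem:Q}(i) and $P(x_N)\ge A_0$, we have
\begin{equation}\label{eq:low}
|P(x_N)|\le\vt^4|x|.
\end{equation}
Moreover, $|x_N||P'|\le P(x_N)-A_0$ and $P(x_N)\ge A_0+\eps|x_N|^\beta$. If $|x|$ were large, Lemma~\ref{lem:Q}(ii) with $\tilde P=0$ would therefore give $Q_P(x)>0$. So $x$ is bounded. Since $P(x_N)\ge A+(1-\beta)\eps|s|^\beta$, so are $A$ and $s$.

\emph{Step 3.} Suppose that $\mathcal Z\ne\emptyset$, and take $(A,s,x)\in\mathcal Z$ with $A$ maximal. We may assume that $s>0$. Put
\[
P=P_{A,s},\qquad\gamma=\eps s^\beta,\qquad\varphi(\tau)=1-\beta+\beta\tau-|\tau|^\beta.
\]
Let $z$ be either $x$ or a point with
\begin{equation}\label{eq:inner}
|z|\ge r_0,\qquad|z'|=\vt|z_N|,\qquad P(z_N)\le\tfrac12\vt^3|z|,
\end{equation}
and let $\tilde P=P_{A,z_N}$ and $\tau=z_N/s$. Since $A_0\le A\le P(0)$ and $\eps\le1/r_0$, both $|P(z_N)|$ and $|\tilde P(z_N)|$ are at most $\vt^3|z|$.

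We have $Q_{\tilde P}(z)\ge0$ by \eqref{eq:tube} and continuity. Indeed, if $z=x$, then $z\in\ov H_{\tilde P}$. In the case \eqref{eq:inner}, both $z$ and its mirror image lie in $T_{\sgn z_N}\cup B_{1000r_0}$, and $W_{\tilde P}/\delta_{\tilde P}$ is invariant under the reflection. For $F=P-\tilde P$ we have $F(z_N)=\gamma\varphi(\tau)$ and $|z_N||F'|\le2\gamma(1+|\tau|)$. As $\varphi\ge0$ on $[0,\infty)$, Lemma~\ref{lem:Q}(ii) yields
\begin{equation}\label{eq:key}
Q_P(z)\ge\gamma J(z)\Bigl[\tfrac12\varphi(\tau)_+-C(1+|\tau|)\Bigl(\frac{|z'|}{|z_N|}+\mathbf 1_{\{\tau<0\}}\Bigr)\Bigr].
\end{equation}
Now $\varphi(\tau)\ge c(1+\tau)$ on $[0,\infty)\setminus[\frac12,2]$. Taking $z=x$ and $\theta$ small, we conclude that $s/2\le x_N\le2s$. In particular $s\ge50r_0$, and by \eqref{eq:low},
\begin{equation}\label{eq:Psmall}
|P(\sigma)|\le C\vt^4(s+|\sigma|)\qquad\text{for all }\sigma\in\R.
\end{equation}

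\emph{Step 4.} We carry \eqref{eq:key} from the inner cone to $x$ by comparison in
\[
U=H_P\cap\{|z|>r_0,\ |z'|>\vt|z_N|\}\subset\Omega.
\]
Let $p(\sigma)=P(\sigma)e_1+\sigma e_N\in\partial H_P$. Put $\Phi=c_1\Phi_+-C_1\Phi_-$, where
\[
\Phi_+(z)=\lambda(s)\int_{s/4}^{4s}\frac{\varphi(\sigma/s)\,d\sigma}{|z-p(\sigma)|^N},\qquad
\Phi_-(z)=\int_\R\frac{\lambda(2+|\sigma|)(1+|\sigma|/s)(\vt+\mathbf 1_{\{\sigma<0\}})}{|z-p(\sigma)|^N}\,d\sigma .
\]
The functions $\delta_P\Phi_\pm$ are Poisson integrals, so they are harmonic in $H_P$. By \eqref{eq:Psmall}, the segment $p([s/4,4s])$ does not meet $\ov U$. Hence $\delta_P\Phi_+$ is bounded in $U$ and vanishes on $\ov U\cap\partial H_P$. We claim that
\begin{equation}\label{eq:bdry}
Q_P\ge\gamma\Phi\qquad\text{on }\partial U\cap H_P
\end{equation}
if $c_1$ is small and $C_1$ is large, independently of $\theta$.

First let $z\in\partial U\cap H_P$ not satisfy \eqref{eq:inner}. Then $|z|=r_0$ or $P(z_N)>\frac12\vt^3|z|$. So $Q_P(z)\ge0$ by \eqref{eq:core} or Lemma~\ref{lem:Q}(i). In both cases $|z|\le s/10$, in the second by \eqref{eq:Psmall}. Therefore $\Phi_+(z)\le C\lambda(s)s^{1-N}\le C\Phi_-(z)$, where the last inequality uses $\sigma\in[-2s,-s]$. Thus $\Phi(z)\le0$.

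Next let $z$ satisfy \eqref{eq:inner}. Then $|z-p(\sigma)|\asymp|z'|+|\sigma-z_N|$. Integrating over $|\sigma-z_N|\le|z'|$ gives
\[
\Phi_-(z)\ge cJ(z)(1+|\tau|)(\vt+\mathbf 1_{\{\tau<0\}}).
\]
If $\tau\in[\frac18,8]$, then $\Phi_+(z)\le CJ(z)(\varphi(\tau)+\vt)$, because $\varphi$ is Lipschitz on this interval. For the other $\tau$,
\[
\Phi_+(z)\le C\lambda(s)s(s+|z|)^{-N}\le C\lambda(|z|)|z|^{1-N}\le C\vt J(z).
\]
Together with \eqref{eq:key}, this proves \eqref{eq:bdry}.

We apply the Phragm\'en--Lindel\"of principle to $\delta_P(Q_P-\gamma\Phi)$ in $U$ and obtain $Q_P(x)\ge\gamma\Phi(x)$, by continuity if $x\in\partial H_P$. Now $|x-p(\sigma)|\asymp\theta s+|\sigma-x_N|$, and $\varphi(\tau)\ge c(\tau-1)^2$ on $[\frac14,4]$. In $\Phi_+$ we integrate on the side of $x_N$ away from $s$, and we find
\[
\Phi(x)\ge\lambda(s)s^{1-N}\Bigl(c\int_0^{1/4}\frac{\tau^2\,d\tau}{(\theta+\tau)^N}-C\theta^{4-N}-C\Bigr).
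\]
The integral is at least $c\log(1/\theta)$ if $N=3$ and at least $c\theta^{3-N}$ if $N\ge4$. For small $\theta$ we get $Q_P(x)>0$, a contradiction.

Thus $\mathcal Z=\emptyset$, and \eqref{eq:tube} holds for all $A\ge A_0$. We take $s=\pm r_0$ and let $\eps\to0$. This gives $W_A\ge0$ on $K\cap H_A$, and hence in $H_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Let $A_*$ be the infimum of all $A_0$ such that $W_A\ge0$ in $H_A$ for every $A\ge A_0$. For $A_0=2000r_0$, condition \eqref{eq:core} is vacuous, so $A_*<\infty$. Also $A_*>-\infty$, since otherwise $K$ would contain the negative $x_1$-axis.

Suppose that $W_A\not\equiv0$ for all $A\ge A_*$, and take $r_0$ so large that $|A_*|+1\le\vt^5r_0$. By Lemma~\ref{lem:open} and the compactness of $[A_*,2000r_0]$, condition \eqref{eq:core} holds for some $A_0\in(A_*-1,A_*)$ and some $\sigma_0$. Proposition~\ref{prop:core} then contradicts the definition of $A_*$. Hence $u$ is symmetric about a plane $\{x_1=A\}$ with $A\ge A_*$, and it is nondecreasing in $x_1$ for $x_1>A$.

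The same holds for every direction $e\perp e_N$. After a translation, $u$ is even in $x_1,\dots,x_{N-1}$. If $\{x\cdot e=A\}$ is a plane of symmetry, then so is $\{x\cdot e=-A\}$. Since $K$ is not periodic in the direction $e$, we must have $A=0$. The theorem follows.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection*{Proof of Theorem~\ref{Theo1} (completed)}
If $K$ is bounded, we are in the setting of \cite{Re,Si}. One can also argue directly. By the proof of Lemma~\ref{lem:two}, $u$ has a plane of symmetry in every direction, since otherwise $K$ would contain a ray. All these planes contain the barycenter of $K$. So $u$ is radial, and (i) holds.

Let $K$ be unbounded. Then (A1) holds by \eqref{eq:rep} and Theorem~\ref{thm:conf}. We check (A2) with $\lambda(r)=M(r)/\log r$. The first two conditions follow from $\omega(r)\le C/\log r$. Let $x=\pm re_3$ and $\vt r\le\sigma\le r$, with $r$ large. Lemma~\ref{lem:thin}, applied in $B_{4r}$, gives $\omega(x,\sigma)\le C/\log r$ and $M(x,\sigma)\asymp M(r)$. This yields the upper bound for $\mu(B_\sigma(x))$. By Lemma~\ref{lem:two} and (C), $K$ meets $B_{\sigma/2}(x)$, and Lemma~\ref{lem:mass} yields the lower bound.

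By Theorem~\ref{thm:sym}, we may assume that $u$ depends only on $(|x'|,x_3)$ and is nondecreasing in $|x'|$. Each nonempty horizontal section of $K$ is then a disc or a point centered on the axis, and $0$ is still an interior point of $K$. It remains to bound the radii of these discs and to determine the growth of $u$.

\emph{Step 1.} Let $x\in K$ lie on the axis, and let $f>0$ be the radius of its section. We claim that
\begin{equation}\label{eq:radius}
\rho\le CM(x,\rho)\qquad\text{for some }\rho\ge f/2.
\end{equation}
If $K$ contains $\{|y'|\le f/2,\ x_3\le y_3\le x_3+f\}$, this follows from Lemma~\ref{lem:A}(ii). Otherwise $\partial\Omega$ meets every vertical segment $\{y'\}\times[x_3,x_3+f]$ with $f/2<|y'|<f$. Then $\mu(B_{2f}(x))\ge cf^2$, and \eqref{eq:radius} holds with $\rho=2f$. In particular, $f\le C\log^2(2+|x_3|)$.

\emph{Step 2: $u(x)\le C\log(2+|x|)$.} Let $r$ be large and $t=\log r$. Let $\Sigma$ be the segment $|x_3|\le r(1+1/t)$ of the axis. By \eqref{eq:basic} and Theorem~\ref{thm:conf},
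\[
\frac1{4\pi}\int_{B_r}\frac{d\mu(y)}{|x-y|}\le M(x,r)+\frac{\mu(B_r)}{4\pi r}\le\Bigl(1+\frac Ct\Bigr)m(0,r)\qquad\text{for }x\in\Sigma.
\]
By Step 1, $\int_\Sigma|x-y|^{-1}dx_3\ge2(t-C\log t)$ for $y\in K\cap B_r$. Integrating over $\Sigma$, we get
\[
r\,\partial_rm(0,r)=\frac{\mu(B_r)}{4\pi r}\le\Bigl(\frac1t+C\,\frac{\log t}{t^2}\Bigr)m(0,r).
\]
Hence $m(0,r)\le C\log r$, and the claim follows because $u$ is subharmonic.

\emph{Step 3: the same bound holds along the whole axis.} Let $x\in K$ lie on the axis. The projection of a chain onto the axis is again a chain. So every point of the axis is within distance $1$ of a point of $K$ on the axis. Lemma~\ref{lem:B} with $k=2$ gives $I''+I'\ge I/\psi$ for $t\ge2$, where $\psi(t)=t+C_2$ and $C_2$ does not depend on $x$. Hence $e^t(I'\psi-I)$ is nondecreasing where $I>0$. For $t\ge t_0\ge2$ it follows that
\[
\Bigl(\frac I\psi\Bigr)'(t)\ge-e^{t_0-t}\frac{I(t_0)}{\psi(t_0)^2},\qquad\text{and thus}\qquad\frac{I(t)}{\psi(t)}\ge\frac12\,\frac{I(t_0)}{\psi(t_0)}.
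\]
We let $t\to\infty$ and use Step 2. This gives $I(t_0)\le C\psi(t_0)$ with $C$ independent of $x$. Therefore $u(y)\le C\log(2+|y-x|)$, and $M(x,\rho)\le C\log(2+\rho)$ by \eqref{eq:mum} and \eqref{eq:basic}. Now \eqref{eq:radius} shows that $K\subset\{|y'|<R_0\}$ for some $R_0$. Varying $x$, we also get $u(y)\le C\log(2+|y'|)$.

\emph{Step 4.} Let $g$ be a bounded harmonic function in $\{|x'|>R_0\}$ with boundary values $u$, and let $w=u-g$. For every $\tau\in\R$, the function $w(\cdot+\tau e_3)-w$ is bounded and harmonic, and it vanishes on the boundary. Comparison with $\pm\eps\log(|x'|/R_0)$ shows that it is zero. So $w$ is a harmonic function of $x'$ alone, has logarithmic growth, and vanishes for $|x'|=R_0$. Hence $w=a\log(|x'|/R_0)$, and $a>0$ because $u$ is unbounded. This proves (ii). Corollary~\ref{Cor1} is an immediate consequence.\qed

\subsection*{Proof of Theorem~\ref{Theo2}}
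Since $u$ is Lipschitz, $\mu(B_\sigma(x))\le C\sigma^{N-1}$. Since $K$ lies in a cylinder, also $\mu(B_\sigma(x))\le C\sigma$ for $\sigma\ge1$. As $N\ge4$, the Newton potential $V$ of $\mu$ is bounded. The function $u+V$ is positive and harmonic in $\R^N$, so it equals a constant $m_\infty>0$. Hence $u$ is bounded and (A1) holds.

To verify (A2) with $\lambda\equiv1$, we only need the lower bound for $\mu(B_\sigma(x))$, where $x$ is on the axis and $\sigma$ is large. By Lemma~\ref{lem:two} and (C), there are points $y_j\in K$ with $j\le(y_j-x)\cdot e_N\le j+1$ for $1\le j\le\sigma/4$. Fix $\varrho\in(0,1)$ so small that $V\ge m_\infty/2$ within distance $\varrho$ of $K$. Let $\nu$ be the sum of the uniform probability measures on the spheres $\partial B_\varrho(y_j)$. Its Newton potential is bounded independently of $\sigma$. On the support of $\nu$, the part of $\mu$ outside $B_\sigma(x)$ contributes at most $C\sigma^{3-N}\le m_\infty/4$ to $V$. Integrating $V$ against $\nu$ gives $\mu(B_\sigma(x))\ge c\sigma$. The conclusion now follows from Theorem~\ref{thm:sym}.\qed

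\appendix

\section{Two barrier estimates}

\begin{Lemma}\label{lem:A}
Let $u$ solve \eqref{eq:main} and be extended by zero to $K$. With a constant $C=C(N)$, the following holds.
\begin{itemize}
\item[(i)] $|\nabla u|\le C$.
\item[(ii)] If $B_\varrho(x)\subset K$, then $\rho\le C\sup_{B_{2\rho}(x)}u$ for some $\rho\ge\varrho$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Let $x\in\Omega$ and $d=\dist(x,K)$. By Harnack's inequality, $u\ge cu(x)$ in $B_{d/2}(x)$. We compare $u$ from below with a radial harmonic function in $B_d(x)\setminus B_{d/2}(x)$. At a point of $\partial B_d(x)\cap K$ this gives $1=|\nabla u|\ge cu(x)/d$. Hence $|\nabla u(x)|\le Cu(x)/d\le C$.

(ii) Let $\rho=\dist(x,\Omega)$. In $B_{2\rho}(x)\setminus B_\rho(x)$, the subharmonic function $u$ lies below the radial harmonic function with boundary values $0$ and $\sup_{B_{2\rho}(x)}u$. It remains to compare the normal derivatives at a point of $\partial B_\rho(x)\cap\partial\Omega$.
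\end{proof}

\section{Carleman's inequality}

Let $N=3$ and $v=(u-2\sup|\nabla u|)_+$. Then $v$ vanishes within distance $2$ of $K$.

\begin{Lemma}\label{lem:B}
For $x\in\R^3$, the function $I(t)=\|v(x+e^t\,\cdot\,)\|_{L^2(S^2)}$ is nondecreasing. On $\{I>0\}$, its derivative is locally Lipschitz and $I''+I'\ge0$. Moreover, for almost every $t\ge2$ in this set the following holds. Suppose that $K$ contains $k\in\{2,3\}$ points within distance $1$ of $\partial B_{e^t}(x)$ whose directions from $x$ have mutual distances at least $\gamma\in[4e^{-t},2]$. Then
\[
I''+I'\ge\Bigl(\frac{2t}k+C\log\frac4\gamma\Bigr)^{-1}I .
\]
\end{Lemma}

\begin{proof}
Let $f=v(x+e^t\,\cdot\,)$. Since $\Delta(v^2)=2|\nabla v|^2$, the function $I$ is nondecreasing and
\[
(I^2)''+(I^2)'=2\int_{S^2}\bigl((\partial_tf)^2+|\nabla_{S^2}f|^2\bigr).
\]
As $(I')^2\le\int_{S^2}(\partial_tf)^2$, we get $I(I''+I')\ge\|\nabla_{S^2}f\|^2$.

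Under the additional assumption, $f$ vanishes on $k$ caps of radius $e^{-t}$ with $\gamma$-separated centers. Let $\nu$ be the uniform probability measure on their union, and let $-\Delta_{S^2}G=\nu-\frac1{4\pi}$. The Green function of $S^2$ is $-\frac1{2\pi}\log|p-q|$ up to a constant. Hence
\[
\|\nabla_{S^2}G\|^2\le\frac1{2\pi}\Bigl(\frac tk+C\log\frac4\gamma\Bigr).
\]
Since $\int f\,d\nu=0$, the mean of $f$ is $\bar f=-\int\nabla_{S^2}f\cdot\nabla_{S^2}G$. By the Poincar\'e inequality,
\[
I^2\le4\pi\bar f^2+\tfrac12\|\nabla_{S^2}f\|^2\le\Bigl(\frac{2t}k+C\log\frac4\gamma\Bigr)\|\nabla_{S^2}f\|^2.\qedhere
\]
\end{proof}

\end{document}
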